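# The classification of infinite simple 2-local compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every saturated fusion system over a discrete 2-toral group has an identity component, which is the fusion system of a connected 2-compact group. Consequently the infinite simple systems are those of the center-free simple compact Lie groups and of $\mathrm{DI}(4)$. The connected systems correspond to pairs consisting of a 2-adic root datum and an odd order group of outer automorphisms. This extends the Andersen–Grodal classification to 2-local compact groups, whose loop spaces need not have finite cohomology. The proof is an induction on the number of roots, and does not use the classification of finite simple groups.

## 1. Introduction

This paper extends the classification of connected 2-compact groups, due to Andersen–Grodal [AG09] and Møller [Mø], to the 2-local compact groups of Broto–Levi–Oliver [BLO07]. These are given by saturated fusion systems over discrete 2-toral groups. They include the 2-compact groups, but their loop spaces need not have finite mod 2 cohomology, and their Weyl groups need not be reflection groups. The result is easiest to state for simple systems.

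**Theorem 1.1** (Classification; simple version). *The simple saturated fusion systems over infinite discrete 2-toral groups are exactly the fusion systems of the center-free simple compact connected Lie groups and of the 2-compact group $\mathrm{DI}(4)$.*

A *discrete 2-toral group* is a 2-group $S$ with a normal subgroup $T\cong(\mathbb Z/2^\infty)^r$ of finite index. A saturated fusion system $\mathcal F$ over $S$ [BLO07, Def. 2.2] has a unique centric linking system $\mathcal L$ [LL], and hence a classifying space $B\mathcal F=|\mathcal L|^\wedge_2$. Each 2-compact group $X$ has such a system $\mathcal F_X$, with $B\mathcal F_X\simeq BX$, and similarly for compact Lie groups [BLO07, §§9–10].

An element of $S$ is *toral* if it is $\mathcal F$-conjugate into $T$, and $\mathcal F$ is *connected* if all elements are toral. A saturated subsystem $\mathcal E$ over $R\le S$ is *normal* [OR, Def. 1.4] if:

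- $R$ is strongly closed, and $\mathrm{Aut}_{\mathcal F}(R)$ preserves $\mathcal E$;
- every $\mathcal F$-morphism between subgroups of $R$ is an $\mathcal E$-morphism followed by an element of $\mathrm{Aut}_{\mathcal F}(R)$;
- every $\alpha\in\mathrm{Aut}_{\mathcal E}(R)$ extends to some $\tilde\alpha\in\mathrm{Aut}_{\mathcal F}(RC_S(R))$ with $[\tilde\alpha,C_S(R)]\le Z(R)$.

The system is *simple* if it has no proper non-trivial normal subsystem.

A *$\mathbb Z_2$-root datum* $\mathbf D=(W_0,L,\{\mathbb Z_2b_\sigma\})$ consists of a finite reflection group $W_0$ on a $\mathbb Z_2$-lattice $L$, and a $W_0$-equivariant family of rank one submodules $\mathbb Z_2b_\sigma\supseteq(1-\sigma)L$ indexed by the reflections. We write $\mathrm{Out}(\mathbf D)=\mathrm{Aut}(\mathbf D)/W_0$.

In Construction 3.1 we attach a root datum $\mathbf D_{\mathcal F}$ to any $\mathcal F$. Its lattice is $L=\mathrm{Hom}(\mathbb Z/2^\infty,T)$. Its reflections are those reflections in the Weyl group $W=\mathrm{Aut}_{\mathcal F}(T)$ which are induced, up to conjugacy, by toral elements. Our main theorem has no hypothesis beyond saturation.

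**Theorem 1.2** (The identity component). *Let $\mathcal F$ be a saturated fusion system over a discrete 2-toral group $S$. The toral elements form a subgroup $S_0$ of $S$. Among the normal subsystems of $\mathcal F$ containing $T$ there is a smallest one, $\mathcal F_0$, and it is a system over $S_0$. Moreover $\mathcal F_0\cong\mathcal F_X$, where $X$ is the connected 2-compact group with root datum $\mathbf D_{\mathcal F}$.*

In particular $B\mathcal F_0\simeq BG^\wedge_2\times B\mathrm{DI}(4)^s$ for some compact connected Lie group $G$ and $s\ge0$. For connected systems we obtain complete invariants.

**Theorem 1.3** (Classification; connected version). *The rule $\mathcal F\mapsto(\mathbf D_{\mathcal F},W/W_0)$ is a bijection from isomorphism classes of connected saturated fusion systems over discrete 2-toral groups to isomorphism classes of pairs $(\mathbf D,\Gamma)$, where $\mathbf D$ is a $\mathbb Z_2$-root datum and $\Gamma\le\mathrm{Out}(\mathbf D)$ is finite of odd order. If $X$ is the connected 2-compact group with root datum $\mathbf D$, then*
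$$B\mathcal F\simeq(BX_{h\Gamma})^\wedge_2\qquad\text{and}\qquad\mathrm{Out}(B\mathcal F)\cong N_{\mathrm{Out}(\mathbf D)}(\Gamma)/\Gamma .$$

Here $\Gamma$ acts on $BX$ through the equivalence $B\mathrm{Aut}(BX)\simeq(B^2\mathcal Z(\mathbf D))_{h\mathrm{Out}(\mathbf D)}$ of [AG09, Thm. 1.2], where $\mathcal Z(\mathbf D)$ is the center. The case $\Gamma=1$ is the classification of connected 2-compact groups.

González [Go] calls $\mathcal F$ *irreducible* if no proper normal subsystem contains $T$.

**Corollary 1.4** (Recognition of 2-compact groups). *The following are equivalent:*

1. *$\mathcal F$ is the fusion system of a connected 2-compact group;*
2. *$\mathcal F$ is irreducible;*
3. *$\mathcal F$ is connected and $W$ is generated by reflections.*

The restriction to the prime 2 is necessary. For each odd $p$ there are infinite simple systems which come from no compact Lie group or $p$-compact group [GLR], [OR]. Our results say nothing new when $S$ is finite, and we do not enumerate the non-connected systems with a given identity component.

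### Organization and method

Section 2 embeds $S$ in a group $N$ which serves as a maximal torus normalizer. The proof of Theorem 1.2 then has three steps.

*Step 1 (Section 3).* We construct the roots, and show that a toral element with square in $T$ is, modulo $T$, a product of commuting root elements. Reflections arise by conjugating such an element into $T$ and following the elements of $T$ which are thereby moved out.

*Step 2 (Section 4).* We show that $\mathcal F$ is generated by morphisms defined on overgroups of $T$, together with explicit *elementary automorphisms*.

*Step 3 (Section 5).* The subgroup $N_0$ generated by $T$ and the root elements is determined by the root datum, and so is the fusion which elementary automorphisms induce on it. This lets us compare $\mathcal F$ with $\mathcal F_X$.

Section 6 derives the other statements. The algebra of root data that we need is in the appendix.

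### Related work

The closest earlier result is due to González [Go], who raised the classification problem, introduced irreducible components, and proved the rank one case of Theorem 1.2. Oliver–Ruiz [OR] proved Theorem 1.1 when $S$ has an abelian subgroup of index 2. Theorem 1.1 is an infinite counterpart of Solomon's conjecture [SS] that the Benson–Solomon systems are the only exotic simple systems over finite 2-groups.

Root elements are modelled on the root subgroups of Tits [Ti], Dwyer–Wilkerson [DW05] and Andersen–Grodal [AG08]. The appendix is a variant of their results. Inductive comparison of two groups through a common torus normalizer is the strategy of [AGMV], [AG09] and [Mø]. We rely on the Levi–Libman theorem [LL], which Molinier [Mol] made independent of the classification of finite simple groups.

## 2. Preliminaries on toral subgroups

Fix $\mathcal F,S,T,W,L$ as above. We write $T=(L\otimes\mathbb Q)/L$ multiplicatively, $P^\circ$ for the maximal subtorus of $P$, and $c_g$ for conjugation by $g$.

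**Recollection 2.1.** Besides the Sylow, extension and continuity axioms, we use the following facts.

1. For $P\le S$, some morphism defined on $N_S(P)$ carries $P$ to a fully normalized subgroup. If $P$ is fully normalized, then $N_{\mathcal F}(P)$ is saturated [BLO14, Lem. 1.7, Thm. 2.3].
2. Every morphism is a composite of restrictions of automorphisms of centric radical subgroups [BLO07, Thm. 3.6].
3. If $P<Q$ are discrete 2-toral groups, then $P<N_Q(P)$ [BLO07, Lem. 1.8].

**Construction 2.2** (The normalizer). The subgroup $C=C_S(T)$ is centric and is $\mathcal F$-conjugate only to itself. Put $N=\mathrm{Aut}_{\mathcal L}(C)$. By the standard properties of linking systems [BLO07, §4], [BLO14, Appendix]:

- $N$ contains $S$ with finite odd index;
- $T$ and $C$ are normal in $N$, and $C_N(C)\le C$;
- conjugations in $N$ between subgroups of $S$ are morphisms of $\mathcal F$.

The map $N\to W$, $x\mapsto\bar x$, is onto by the extension axiom. An element of odd order which centralizes $T$ and $C/T$ centralizes $C$, and so is trivial. The elements centralizing both $T$ and $C/T$ therefore form a normal 2-subgroup of $N$, and hence lie in $C$.

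Every 2-subgroup $P\le N$ is conjugate into $S$. Call $\varphi:P\to N$ an *$\mathcal F$-map* if $c_m\varphi c_n^{-1}$ is a morphism of $\mathcal F$ for some $m,n\in N$. Such maps are closed under composition, restriction and inversion, and they send subtori into $T$. A 2-subgroup is *toral* if it admits an $\mathcal F$-map to $T$. For $B\le T$, we say that $x\in N$ is *toral over $B$* if $\langle B,x\rangle$ is toral.

**Lemma 2.3.**

1. *If $U$ is normal in a 2-subgroup $P\le N$, then every $\mathcal F$-map $\iota:U\to T$ extends to an $\mathcal F$-map $P\to N$.*
2. *Every $\mathcal F$-map between subgroups of $T$ is induced by $W$. Hence a toral subgroup $U$ has an $\mathcal F$-map to $T$ which is the identity on $U\cap T$.*

*Proof.* Assume $P\le S$, and choose $\varphi:N_S(U)\to S$ with $\varphi(U)$ fully normalized. By the extension axiom, $\varphi\iota^{-1}$ extends over $T$, so it is induced by some $n\in N$. Then $c_n^{-1}\varphi$ extends $\iota$. For (2), take $P=T$. ∎

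**Lemma 2.4.** *Let $x$ be toral over $B\le T$.*

1. *If $x$ centralizes a subtorus $A$, then $x$ is toral over $AB$. In particular $\bar x=1$ implies $x\in T$.*
2. *All elements of $Tx$ are toral over $B$.*
3. *If $x'$ is toral over $B$ and commutes with $x$ modulo $T$, then $xx'$ is toral over $B$.*
4. *The element $x$ centralizes $C/T$, and every toral element with image $\bar x$ lies in $Tx$.*

*Proof.* (1) Extend an $\mathcal F$-map $B\langle x\rangle\to T$ over $AB\langle x\rangle$. The extension sends $A$ into $T$. For the last assertion take $A=T$.

(2) Put $A=C_T(x)^\circ$. Since $T=A[T,x]$, every element of $Tx$ is $T$-conjugate into $Ax$. Now apply (1).

(3) For the same reason, some $x''\in Tx'$ conjugates $x$ into $Ax$, and so normalizes $AB\langle x\rangle$. By Lemma 2.3 there is an $\mathcal F$-map $\varphi$ on $AB\langle x,x''\rangle$ which is the identity on $B$ and has $\varphi(x)\in T$. By (2), $x''$ is toral over $B$, hence so are $\varphi(x'')$ and $\varphi(xx'')$. Thus $xx''$ is toral over $B$, and so is $xx'\in Txx''$.

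(4) Let $\Delta$ be the set of toral $T$-cosets in $Cx$. It is a normal subset of the finite 2-group $C\langle x\rangle/T$. If $|\Delta|>1$, then $xT$ commutes with another member $x'T$. This is clear if $xT$ is central. Otherwise its conjugacy class has even size, so $xT$ fixes a second point of that class. By (3) and (1), $x^{-1}x'\in T$, a contradiction.

Thus $\Delta=\{xT\}$, and $x$ centralizes $C/T$. If $x'$ is toral with $\bar x'=\bar x$, then $x^{-1}x'$ centralizes $T$ and $C/T$. So $x'\in Cx$, and $x'T\in\Delta$. ∎

For $B\le T$ put $V(B)=\{v\in T: v^2\in B\}$.

**Lemma 2.5.** *Let $T/B$ have rank $n$. Then $C_W(B)$ acts faithfully on $T/B$. Its elements acting trivially on $V(B)/B$ commute with each other, and any set of commuting reflections in it has at most $n$ members.*

*Proof.* The automorphisms of $T$ which are trivial on $B$ and $T/B$ form the torsion-free group $\mathrm{Hom}(T/B,B)$. A finite subgroup of the kernel of $\mathrm{GL}_n(\mathbb Z_2)\to\mathrm{GL}_n(\mathbb F_2)$ has exponent at most 2, since the kernel of reduction mod 4 is torsion-free. The last claim follows by simultaneous diagonalization. ∎

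## 3. First part of the proof of Theorem 1.2: Roots

Let $\Sigma$ be the set of reflections in $W$ of the form $\bar x$ with $x$ toral, and put $W_0=\langle\Sigma\rangle$. Reflections over $\mathbb Z_2$ have order 2. By Recollection 7.1(1), $\Sigma$ contains every reflection of $W_0$.

**Construction 3.1** (The root datum). For $\sigma\in\Sigma$ put $T^\sigma=C_T(\sigma)^\circ$ and $T_\sigma=[T,\sigma]$. Then $T=T^\sigma T_\sigma$ and $C_W(T^\sigma)=\langle\sigma\rangle$.

A toral $x$ with $\bar x=\sigma$ admits an $\mathcal F$-map $\iota:T^\sigma\langle x\rangle\to T$ which is the identity on $T^\sigma$, unique up to composition with $\sigma$. Call $x$ a *root element* if $\iota(x)\in T_\sigma$, and let $R_\sigma$ be the set of these.

The $T$-conjugacy classes in $Tx$ are the cosets of $T_\sigma$, and each meets $T^\sigma x$. Since $\iota(ax)=a\iota(x)$ for $a\in T^\sigma$, exactly one class consists of root elements. By Lemma 2.4(4), $R_\sigma$ is a single coset of $T_\sigma$. The group $N$ permutes the sets $R_\sigma$.

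All $\xi\in R_\sigma$ have the same square $h_\sigma$. It lies in $T$ by Lemma 2.4(1) and is fixed by $\sigma$, so it is fixed by $\iota$. Hence $y=\iota(\xi)\in T_\sigma$ satisfies
$$y^2=h_\sigma,\qquad h_\sigma^2=1,\qquad y\notin T^\sigma\langle h_\sigma\rangle .$$
Let $v$ generate the summand of $L$ corresponding to $T_\sigma$. Put $b_\sigma=v$ if $h_\sigma\ne1$, and $b_\sigma=2v$ if $h_\sigma=1$. In the second case $y$ is the involution of $T_\sigma$, so $T=T^\sigma\times T_\sigma$ and $(1-\sigma)L=2\mathbb Z_2v$. Therefore
$$\mathbf D_{\mathcal F}=(W_0,L,\{\mathbb Z_2b_\sigma\})$$
is a root datum, and $W\le\mathrm{Aut}(\mathbf D_{\mathcal F})$. The stabilizer in $W$ of a line acts on it by $\pm1$, so we may choose the $b_\sigma$ such that $W$ permutes the vectors $\pm b_\sigma$.

Put $y_\sigma=b_\sigma/4\in T$. Then $y=y_\sigma^{\pm1}$ and $h_\sigma=b_\sigma/2$. The root $\beta_\sigma$, defined by $\sigma(l)=l+\beta_\sigma(l)b_\sigma$, induces a map $T\to\mathbb Q_2/\mathbb Z_2$ with kernel
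$$Z_\sigma=T^\sigma\langle h_\sigma\rangle .$$
We have $Z_\sigma\cap T_\sigma=\langle h_\sigma\rangle$ and $\beta_\sigma(y_\sigma)=1/2$. For $\xi\in R_\sigma$, let
$$\iota_\xi:Z_\sigma\langle\xi\rangle\to T$$
be the $\mathcal F$-map which is the identity on $Z_\sigma$ and sends $\xi$ to $y_\sigma$.

We note that
$$\text{a toral $x$ with $\bar x=\sigma$ is toral over $B$ if and only if $B\le Z_\sigma$.}\tag{3.1}$$
Indeed, by Lemma 2.4 we may take $x=\xi$, and $\iota_\xi$ gives one implication. Conversely, if $\xi$ is toral over $B$, there is an $\mathcal F$-map $BZ_\sigma\langle\xi\rangle\to T$ which is the identity on $BZ_\sigma$. It sends $\xi$ to $y_\sigma^{\pm1}$, so $y_\sigma\notin BZ_\sigma$. This forces $\beta_\sigma(B)=0$.

For $B\le T$ define
$$\Sigma(B)=\{\sigma\in\Sigma:B\le Z_\sigma\},\qquad \widehat B=\bigcap_{\sigma\in\Sigma(B)}Z_\sigma ,$$
with $\widehat B=T$ if $\Sigma(B)$ is empty. Then $\Sigma(B)\subseteq C_W(B)$, and
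$$\sigma(v)\in v\langle h_\sigma\rangle\quad\text{for }\sigma\in\Sigma(B),\ v\in V(B).\tag{3.2}$$

**Lemma 3.2.** *Suppose $x$ is toral over $B$ and inverts $T/B$. Then $x$ is toral over $B\langle h_\sigma\rangle$ for each $\sigma\in\Sigma(B)$.*

*Proof.* Assume $h_\sigma\neq1$. The element $\bar x$ is central in $C_W(B)$, so $x$ preserves $R_\sigma$ and inverts $T_\sigma$. As $T_\sigma$ is divisible, $x$ centralizes some $\xi\in R_\sigma$. Extend $\iota_\xi$ to $\psi$ on $Z_\sigma\langle\xi,x\rangle$.

The element $\psi(x)$ normalizes $T^\sigma$, so it commutes with $\sigma$ and acts on $T_\sigma$ by a sign. It centralizes $y_\sigma$, which has order 4, so it centralizes $T_\sigma$. By Lemma 2.4(1), it is toral over $BT_\sigma$, which contains $h_\sigma$. Since $\psi$ is the identity on $B\langle h_\sigma\rangle$, the result follows. ∎

If $x$ is toral over $B$, then $B$ lies in a subgroup of $T$ which is maximal with this property. This follows from Lemma 2.4(1), since $C_T(x)/C_T(x)^\circ$ is finite.

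**Lemma 3.3.** *Let $B$ be maximal among the subgroups of $T$ over which $x$ is toral, and suppose $x^2\in B$. Let $n$ be the rank of $T/B$.*

1. *$\Sigma(B)$ consists of $n$ commuting reflections, with product $\bar x$.*
2. *If $\iota:B\langle x\rangle\to T$ is an $\mathcal F$-map which is the identity on $B$, then $\iota(x)\notin Z_\sigma$ for all $\sigma\in\Sigma(B)$.*

*Proof.* Since $B\ge C_T(x)^\circ$ and $\bar x^2=1$, the element $x$ inverts $T/B$. So $V=V(B)$ normalizes $B\langle x\rangle$, and any $\iota$ as in (2) extends to $\varphi$ on $V\langle x\rangle$.

The elements of $\varphi(V)$ are toral over $B$. If $\varphi(v)\in T$, then $x$ is toral over $B\langle v\rangle$, so $v\in B$. By Lemma 2.4(1), $\varphi$ therefore embeds $V/B\cong(\mathbb Z/2)^n$ in $C_W(B)\le\mathrm{GL}_n(\mathbb Z_2)$. In a suitable rational basis the image is the group of all diagonal sign matrices. It thus contains $n$ commuting reflections $\sigma_i=\overline{\varphi(v_i)}$ with product $\bar x$. These lie in $\Sigma(B)$ by (3.1).

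By Lemma 3.2 and maximality, $h_\sigma\in B$ for all $\sigma\in\Sigma(B)$. So (3.2) and Lemma 2.5 give $\Sigma(B)=\{\sigma_1,\dots,\sigma_n\}$.

If $\iota(x)\in Z_{\sigma_i}$, then $\varphi(v_i)$ is toral over $B\langle\iota(x)\rangle$ by (3.1). Then $x$ is toral over $B\langle v_i\rangle$, contradicting maximality. ∎

**Lemma 3.4.** *Let $\sigma\ne\tau$ be commuting elements of $\Sigma$, let $\xi\in R_\sigma$ and $\eta\in R_\tau$, and put $B=Z_\sigma\cap Z_\tau$. Then $\iota_\xi$ extends to an $\mathcal F$-map $\psi$ on $Z_\sigma\langle\xi,\eta\rangle$. For any such extension:*

1. *if $\Sigma(B)=\{\sigma,\tau\}$, then $\psi(\eta)\in R_\tau$;*
2. *otherwise $\psi(\eta)$ acts on $T$ as $\sigma\tau$.*

*Proof.* We have $T_\sigma\le T^\tau$ and $T_\tau\le T^\sigma$. So $B$ contains $h_\sigma$, $h_\tau$ and $[\xi,\eta]\in T_\sigma\cap T_\tau$. Hence $\eta$ normalizes $Z_\sigma\langle\xi\rangle$, and $\psi$ exists.

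The group $V(B)/B$ has basis $y_\sigma,y_\tau$. By (3.2) and Lemma 2.5, the members of $\Sigma(B)$ acting trivially on it are exactly $\sigma$ and $\tau$. Therefore
$$C_W(B)\text{ permutes the two sets }\{y_\sigma^{\pm1}\}\text{ and }\{y_\tau^{\pm1}\}.\tag{3.3}$$
The element $x=\psi(\eta)$ acts on $T^\sigma$ as $\tau$ does, so $\bar x$ is $\tau$ or $\sigma\tau$. Also $x^2=h_\tau$, and $\iota_\eta\psi^{-1}$ is an $\mathcal F$-map on $B\langle x\rangle$ which is the identity on $B$ and sends $x$ to $y_\tau$.

Suppose $\bar x=\sigma\tau$. Choose $B'\ge B$ maximal such that $x$ is toral over $B'$. By Lemma 3.3(1), $|\Sigma(B')|=2$. If $\Sigma(B)=\{\sigma,\tau\}$, then $B'=B$, and $y_\tau\in Z_\sigma$ contradicts Lemma 3.3(2). So $\Sigma(B)\ne\{\sigma,\tau\}$.

Suppose $\bar x=\tau$. Write $x=a\eta'$ with $a\in T^\tau$ and $\eta'\in R_\tau$. Then $\iota_{\eta'}(x)=ay_\tau$ is $C_W(B)$-conjugate to $y_\tau$ and is not in $Z_\tau$. By (3.3) it equals $y_\tau^{\pm1}$. So $a\in T_\tau$ and $x\in R_\tau$.

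It remains to show that $\Sigma(B)$ has no third member $\pi$ in this case. Such a $\pi$ would interchange $y_\sigma B$ and $y_\tau B$, so $h_\pi\in y_\sigma y_\tau B$ by (3.2). The map $\iota_x\psi$ is the identity on $B$ and sends $\xi\eta$ to $y_\sigma y_\tau$. By (3.3), *every* $\mathcal F$-map $B\langle\xi\eta\rangle\to T$ which is the identity on $B$ then sends $\xi\eta$ into $h_\pi B$. But Lemma 3.2 gives an $\mathcal F$-map $B\langle h_\pi,\xi\eta\rangle\to T$ which is the identity on $B\langle h_\pi\rangle$. This contradicts injectivity. ∎

A *frame* $(A;\xi_1,\dots,\xi_n)$ consists of a subgroup $A=\widehat A$ of $T$, such that $\Sigma(A)=\{\sigma_1,\dots,\sigma_n\}$ is a set of $n$ commuting reflections, together with elements $\xi_i\in R_{\sigma_i}$. We abbreviate the index $\sigma_i$ to $i$. Note that $y_j\in Z_i$ exactly when $i\ne j$, and that $V(A)=A\langle y_1,\dots,y_n\rangle$.

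**Proposition 3.5.**

1. *For each frame there is an $\mathcal F$-map $\iota:A\langle\xi_1,\dots,\xi_n\rangle\to T$ which is the identity on $A$ and sends $\xi_i$ to $y_i$. In particular the $\xi_i$ commute.*
2. *In the situation of Lemma 3.3, there is a frame $(B;\xi_1,\dots,\xi_n)$ with $x\in B\xi_1\cdots\xi_n$.*

*Proof.* (1) We use induction on $n$, the case $n=0$ being trivial. Each $\xi_j$ normalizes $Z_1\langle\xi_1\rangle$, so $\iota_{\xi_1}$ extends to $\psi$ on $Z_1\langle\xi_1,\dots,\xi_n\rangle$.

For $j>1$, the group $Z_1\cap Z_j$ contains $A$ and all $y_k$ with $k\ne1,j$. So $\Sigma(Z_1\cap Z_j)=\{\sigma_1,\sigma_j\}$, and $\psi(\xi_j)\in R_j$ by Lemma 3.4. Put $A'=Z_2\cap\dots\cap Z_n$. Then $(A';\psi(\xi_2),\dots,\psi(\xi_n))$ is a frame, and $A'\ge AT_1$. If $\iota'$ is the map given by induction for this frame, take $\iota=\iota'\psi$.

(2) Choose any frame $(\widehat B;\xi_1,\dots,\xi_n)$. By Lemma 2.4(4), $x\in T\xi_1\cdots\xi_n$. So $x$ is toral over $\widehat B$ by (1), and $B=\widehat B$ by maximality. Since $T=BT_1\cdots T_n$, we can alter each $\xi_i$ within $R_i$ to get $x\in B\xi_1\cdots\xi_n$. ∎

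## 4. Second part of the proof of Theorem 1.2: Generators

**Construction 4.1** (Elementary automorphisms). Fix a frame, and put $U=A\langle\xi_1,\dots,\xi_n\rangle$ and $Q=UV(A)$. A 2-subgroup $P\le N$ is *adapted* to the frame if it contains $Q$ and permutes the groups $\langle\xi_i\rangle$ by conjugation. If a 2-subgroup $P$ merely permutes these groups, then it normalizes $A$, $U$ and $Q$, and $PQ$ is adapted.

Let $P$ be adapted, and extend the map $\iota$ of Proposition 3.5 to $\varphi:P\to N$. The group $\varphi(P)$ normalizes $A$, so it permutes the vectors $\pm b_i$. If $g$ carries $\langle\xi_i\rangle$ to $\langle\xi_j\rangle$, then $\varphi(g)$ carries $\langle y_i\rangle$ to $\langle y_j\rangle$, and hence $b_i$ to $\pm b_j$. Let $J(g)$ be the set of indices $j$ for which this sign is negative.

Put $u=(b_1+\dots+b_n)/8\in T$. Then
$$u\varphi(g)u^{-1}=\Big(\prod_{j\in J(g)}y_j\Big)\varphi(g),$$
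so $u$ normalizes $\varphi(P)$. We call $\rho=\varphi^{-1}c_u\varphi$ an *elementary automorphism* of $P$. It is an $\mathcal F$-map, given by
$$\rho(g)=\Big(\prod_{j\in J(g)}\xi_j\Big)g .\tag{4.1}$$
It is the identity on $U$, so $\rho^4=1$. The element $u$ also normalizes $P$, since $P$ permutes the $\pm b_i$ and contains the $y_i$. We claim that
$$\rho^{-1}c_u\text{ is the identity on }A\text{ and maps }U\text{ into }T.\tag{4.2}$$

To see this, put $B_i=A\langle y_j:j\ne i\rangle$, so that $\Sigma(B_i)=\{\sigma_i\}$. The group $A\langle y_i,\xi_j:j\ne i\rangle$ is toral, by Proposition 3.5 for the frame on $\bigcap_{j\ne i}Z_j$. So $\varphi(y_i)$ is toral over $B_i$, and its square is $h_i\in B_i$. By Lemma 3.3(1) it acts as $1$ or $\sigma_i$. It is not in $T$, because $\langle y_i,\xi_i\rangle$ is not toral by (3.1). Hence it acts as $\sigma_i$, and $\rho(y_i)=\xi_iy_i$. Thus $\rho(y_i^{-1})=y_i\xi_i=c_u(\xi_i)$, which proves (4.2).

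Call an $\mathcal F$-map *decomposable* if it is a composite of restrictions of elementary automorphisms and of $\mathcal F$-maps defined on overgroups of $T$. Conjugations by $N$ are decomposable, and so are inverses of decomposable maps.

**Lemma 4.2.** *Let $U$ be a normal toral subgroup of a 2-subgroup $P\le N$, and put $B=U\cap T$. There is a decomposable map on $P\widehat B$ which is the identity on $\widehat B$ and sends $U$ into $T$.*

*Proof.* We use induction on the finite index $|U:B|$. If $U\ne B$, choose $x\in U\setminus B$ such that $x^2\in B$ and $P$ fixes the coset $xB$. Let $A$ be maximal among the $P$-invariant subgroups of $T$ which contain $BC_T(x)^\circ$ and over which $x$ is toral.

We claim that $x$ is toral over no larger subgroup of $T$. As $x$ inverts $T/A$, an $\mathcal F$-map $\iota:A\langle x\rangle\to T$ extends to $\varphi$ on $V(A)\langle x\rangle$. Let $V_0$ be the set of $v\in V(A)$ such that $x$ is toral over $A\langle v\rangle$. This condition says that $\varphi(v)$ is toral over $\iota(A\langle x\rangle)$, so $V_0$ is a subgroup by Lemma 2.4(3). It is also $P$-invariant. If the claim failed, then $V_0/A$ would be non-trivial. So $P$ would fix a non-trivial element of it, contradicting the choice of $A$.

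By Proposition 3.5(2), $x\in A\xi_1\cdots\xi_n$ for some frame on $A$. For $g\in P$ write $g\xi_ig^{-1}=s_j\xi_j$ with $s_j\in T_j$, where $i\mapsto j$ is a permutation. Since $g$ preserves $Ax$, we have $s_1\cdots s_n\in A$. Hence $s_j\in T_j\cap Z_j=\langle h_j\rangle$, and $P$ permutes the groups $\langle\xi_i\rangle$.

Now (4.2) gives a decomposable map $\psi$ on $PA$ which is the identity on $A=\widehat A\ge\widehat B$ and sends $x$ into $T$. Apply the induction hypothesis to $\psi(U)\le\psi(P)$. ∎

**Theorem 4.3.** *Every $\mathcal F$-map $\varphi:P\to N$ is decomposable. If $P$ has a normal subgroup $B\le T$ with $\varphi(B)\le T$ and $\Sigma(B)=\emptyset$, then $\varphi$ extends to an $\mathcal F$-map on $PT$.*

*Proof.* Let $B\le T$ be any normal subgroup of $P$ with $\varphi(B)\le T$, for example $B=1$. We use induction on $|\Sigma(B)|$.

After conjugating in $N$, we may assume that $\varphi(B)=B$, and that $N_S(B)$ is a Sylow 2-subgroup of $N_N(B)$ containing $P$ and $\varphi(P)$. By Recollection 2.1(1), some $N$-conjugate of $B$ is fully normalized, so $B$ itself is. Thus $\varphi$ lies in the saturated system $\mathcal N=N_{\mathcal F}(B)$. By Recollection 2.1(2), it suffices to treat $\alpha\in\mathrm{Aut}_{\mathcal N}(P)$ with $P$ centric and radical in $\mathcal N$.

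For $A=B$ or $A=T$ we have:
$$\text{if $P\cap A$ is $\mathrm{Aut}_{\mathcal N}(P)$-invariant, then $A\le P$.}\tag{4.3}$$
Indeed, the elements of $\mathrm{Aut}_{\mathcal N}(P)$ which are trivial on $P\cap A$ and $P/(P\cap A)$ form a normal 2-subgroup, so they are inner. They include the conjugations by $N_A(P)$, so $N_A(P)\le P$ by centricity. Recollection 2.1(3) then gives $PA=P$.

In particular $B\le P$. Put $B_1=P\cap T$. Lemma 4.2, applied to $\alpha(B_1)$, gives a decomposable map $\psi$ on $P\widehat B$ which is the identity on $\widehat B$ and has $\psi\alpha(B_1)\le T$. If $\Sigma(B_1)\ne\Sigma(B)$, then $\psi\alpha$ is decomposable by induction, and hence so is $\alpha$.

Suppose $\Sigma(B_1)=\Sigma(B)$, that is, $B_1\le\widehat B$. On $B_1$, the map $\psi\alpha$ is induced by an element of $W$ which normalizes $B$, and hence normalizes $\widehat B$. So $\psi\alpha(B_1)\le\widehat B$. Since $\psi$ is injective and is the identity on $\widehat B$, we get $\alpha(B_1)\le\widehat B\cap P=B_1$. This holds for every $\alpha$, so $T\le P$ by (4.3), and $\alpha$ is decomposable.

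If $\Sigma(B)=\emptyset$, only the last case occurs. Then all centric radical subgroups of $\mathcal N$ contain $T$, which proves the second assertion. ∎

## 5. Third part of the proof of Theorem 1.2: Identification

Let $N_0\trianglelefteq N$ be generated by $T$ and the sets $R_\sigma$. Normalizer extensions are defined in the appendix.

**Lemma 5.1.** *The pair $(N_0,\{R_\sigma\})$ is a normalizer extension of $\mathbf D_{\mathcal F}$.*

*Proof.* The commutation condition follows from Proposition 3.5(1), applied to a frame on $Z_\sigma\cap Z_\tau$. It remains to show that the kernel $K$ of $N_0/T\to W_0$ is trivial.

Let $\tilde\sigma\in N_0/T$ be the image of $R_\sigma$. These involutions generate $N_0/T$, and conjugation permutes them as it permutes the reflections. So $K$ is central. It is a 2-group, because $N_0$ centralizes $C/T$ by Lemma 2.4(4), and hence $K\le C/T$.

The same conjugation rule shows that the $\tilde\sigma$ satisfy the Coxeter relations of the odd index subgroup $W'$ of Recollection 7.1(3). The extension thus splits over $W'$, and therefore $N_0/T\cong K\times W_0$. Write $\tilde\sigma=(k_\sigma,\sigma)$. Then $k_\sigma^2=1$, and $k_\sigma$ depends only on the conjugacy class of $\sigma$. By Recollection 7.1(1), $\sigma\mapsto k_\sigma$ extends to a homomorphism $W_0\to K$. Its graph contains all the $\tilde\sigma$, so $K=1$. ∎

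We next determine the signs in (4.1).

**Lemma 5.2.**

1. *In Construction 4.1, suppose $g$ normalizes $\langle\xi_i\rangle$. The sign by which $\varphi(g)$ acts on $b_i$ depends only on $\xi_i$ and $g$. Denote it by $\varepsilon(\xi_i,g)$.*
2. *If $\xi\in R_\sigma$ and $h_\sigma=1$, then the values of $\varepsilon(\xi,-)$ on the 2-elements of $C_{N_0}(\xi)$ are determined by the normalizer extension $N_0$.*

*Proof.* (1) Take $i=1$, and restrict to $P_1=U\langle g\rangle$. Two extensions $\varphi,\varphi'$ of $\iota$ to $P_1$ differ by an $\mathcal F$-map which is the identity on the normal subgroup $\iota(U)=V(A)$. Since $\Sigma(V(A))=\emptyset$, Theorem 4.3 shows that $\overline{\varphi(g)}$ and $\overline{\varphi'(g)}$ are conjugate by some $w\in C_W(V(A))$. This $w$ permutes $\Sigma(A)$ and fixes $y_1$, so $wb_1=\pm b_1$. Thus, for a given frame, the sign is independent of the extension.

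In the notation of the proof of Proposition 3.5, we may take $\varphi=\varphi_1\psi$, where $\psi$ extends $\iota_{\xi_1}$ over $Z_1P_1$ and $\varphi_1$ extends $\iota'$ over $A'\psi(P_1)$. As $\varphi_1$ is the identity on $T_1$, the sign equals that of $\psi(g)$. This is the sign belonging to the frame $(Z_1;\xi_1)$.

(2) Put $H=C_{N_0}(\xi)$. The function $\varepsilon=\varepsilon(\xi,-)$ is a homomorphism on each 2-subgroup of $H$, and is trivial on $T^\sigma$. It is invariant under $H$-conjugation, since $H$ commutes with $\iota_\xi$. By the focal subgroup theorem for the finite group $H/T^\sigma$, it extends to a character of $H$. So it suffices to find its values on generators.

We have $C_{W_0}(\sigma)=\langle\sigma\rangle\times C_{W_0}(b_\sigma)$. By Recollection 7.1(2), the second factor is generated by the reflections $\tau\ne\sigma$ which commute with $\sigma$. For such $\tau$ and $\eta\in R_\tau$, we have $[\xi,\eta]\in T_\sigma\cap T^\sigma=1$. Hence $H$ is generated by $T^\sigma$, $y_\sigma$, $\xi$ and these elements $\eta$.

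Now $\varepsilon(\xi)=1$, and $\varepsilon(y_\sigma)=-1$ by the proof of (4.2). By Lemma 3.4, $\varepsilon(\eta)=1$ if and only if $\Sigma(Z_\sigma\cap Z_\tau)=\{\sigma,\tau\}$. ∎

**Proposition 5.3.** *Let $\mathcal F'$ be a second saturated system, and suppose that $N_0'=N_0$ as normalizer extensions. If $\rho\in\mathrm{Aut}(P)$ is elementary for $\mathcal F$, then its restriction to $P_0=P\cap N_0$ is an $\mathcal F'$-map.*

*Proof.* The frame defining $\rho$ is also a frame for $\mathcal F'$, and $P_0$ is adapted to it. Let $\rho'$ and $J'$ be the resulting data for $\mathcal F'$. Both $J$ and $J'$ are 1-cocycles on $P_0$ with values in the permutation module $\mathbb F_2^n$.

Suppose $g\xi_ig^{-1}=\xi_j^{\pm1}$ and $h_j\ne1$. Applying $\varphi$ shows that $j\in J(g)$ exactly when the exponent is $-1$. The same holds for $J'$, so the two cocycles agree in these coordinates.

On an orbit of indices $i$ with $h_i=1$, Shapiro's lemma identifies the class of either cocycle with the character $\varepsilon(\xi_i,-)$ of the stabilizer of $i$. These characters agree by Lemma 5.2.

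Hence $J-J'$ is the coboundary of a set $I$ of indices with $h_i=1$. By (4.1), $\rho|_{P_0}=\rho'c_\xi$, where $\xi=\prod_{i\in I}\xi_i$. ∎

**Lemma 5.4.** *Suppose all 2-elements of $N_0$ are toral. Then every $\mathcal F$-map $\varphi$ on a 2-subgroup $P$ with $T\le P\le N_0$ is conjugation by an element of $N$.*

*Proof.* For $g\in P$, the element $\varphi(g)$ is toral. Its image in $W$ is a 2-element of $W_0$, and so lifts to a 2-element of $N_0$. By Lemma 2.4(4), $\varphi(g)\in N_0$.

Writing $\varphi$ as $\varphi_2^{-1}\varphi_1$, we may assume that $P'=\varphi(P)\le S$ is fully normalized. Choose $n\in N$ with $c_n=\varphi$ on $T$. Since $C_{N_0}(T)=T$, the map $\varphi c_n^{-1}$ is an automorphism of $P'$ which is trivial on $T$ and $P'/T$. Such automorphisms form a normal 2-subgroup of $\mathrm{Aut}_{\mathcal F}(P')$, so they lie in $\mathrm{Aut}_S(P')$ by the Sylow axiom. ∎

**Recollection 5.5.** Every $\mathbb Z_2$-root datum is the root datum $\mathbf D_X$ of a connected 2-compact group $X$ [AG09, Thm. 1.2]. The system $\mathcal F_X$ lives on the discrete approximation to the 2-normalizer of a maximal torus. Its morphisms are the homomorphisms commuting up to homotopy with the maps to $BX$ [BLO07, §10]. It is connected [DW94, Props. 5.6, 8.11], and its Weyl group is the reflection group $W_X$ [DW94, Thm. 9.7]. So $N=N_0$ for this system.

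The coroot of $\mathbf D_X$ at $\sigma$ is defined using the elements over $\sigma$ which are conjugate into $T_\sigma$ in the centralizer of $T^\sigma$ in $X$. It generates $(1-\sigma)L$ if these elements are involutions, and $\ker(1+\sigma)$ otherwise [AG09, §8.1]. By adjointness these elements are root elements in the sense of Construction 3.1. Thus $\mathbf D_{\mathcal F_X}=\mathbf D_X$.

*Proof of Theorem 1.2.* Choose $X$ with $\mathbf D_X\cong\mathbf D_{\mathcal F}$, and put $\mathcal E=\mathcal F_X$. By Lemma 5.1 and Proposition 7.2, we may identify the normalizer extension of $\mathcal E$ with $N_0$. We then regard $\mathcal E$ as a system over the Sylow subgroup $S_0=S\cap N_0$.

*Step 1: $\mathcal E$ is a subsystem of $\mathcal F$.* By Theorem 4.3 and Lemma 5.4, the $\mathcal E$-maps are generated by conjugations in $N_0$ and elementary automorphisms. All of these are $\mathcal F$-maps by Proposition 5.3. In particular all 2-elements of $N_0$ are toral for $\mathcal F$.

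The same comparison applies to $\mathcal E$ and its transport along any automorphism of the normalizer extension $N_0$. So all such automorphisms preserve the class of $\mathcal E$-maps. This includes the conjugations by $N$.

*Step 2: $S_0$ is the set of toral elements of $S$.* By Lemma 5.4 and (4.1), the generating maps in Theorem 4.3 carry elements of $N_0$ into $N_0$. Hence all $\mathcal F$-maps do. So $S_0$ is strongly closed, and it contains every toral element of $S$.

*Step 3: $\mathcal E$ is normal.* By Theorem 4.3, Lemma 5.4, Proposition 5.3 and Step 1,
$$\text{every $\mathcal F$-map on a subgroup of $N_0$ is an $\mathcal E$-map followed by conjugation in $N$.}\tag{5.1}$$
Since $N=N_N(S_0)N_0$, this gives the first two conditions for normality.

For the third, each element of $\mathrm{Aut}_{\mathcal E}(S_0)$ is $c_n$ for some $n\in N_{N_0}(S_0)$. This $n$ normalizes $C_S(S_0)=C_C(S_0)$, and
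$$[n,C_S(S_0)]\le N_0\cap C_C(S_0)=C_T(S_0)\le Z(S_0).$$

*Step 4: $\mathcal E$ is smallest.* Let $\mathcal H$ be a normal subsystem over $R\ge T$. Then $R\ge S_0$ by strong closure. Up to conjugation in $N_0$, an elementary automorphism of $\mathcal E$ has the form $\varphi^{-1}c_u\varphi$, with $u\in T$ and $\varphi$ a morphism between subgroups of $S_0$. Write $\varphi=\alpha\varphi_0$ with $\alpha\in\mathrm{Aut}_{\mathcal F}(R)$ and $\varphi_0$ in $\mathcal H$. Then $\varphi^{-1}c_u\varphi=\varphi_0^{-1}c_{\alpha^{-1}(u)}\varphi_0$ lies in $\mathcal H$.

It remains to treat $c_n:P\to S_0$ with $n\in N_0$ and $T\le P\le S_0$. The group $\mathrm{Aut}_{\mathcal H}(T)$ is normal in $W$ and contains a Sylow 2-subgroup of $W_0$. So it contains every reflection of $W_0$, and hence $\bar n$. By the extension axiom, some $\mathcal H$-morphism on $P$ agrees with $c_n$ on $T$. By Lemma 5.4 it is $c_m$ for some $m\in N$. By Proposition 7.2, $n^{-1}m$ acts on $N_0$ as an element of $T$. So $c_n$ lies in $\mathcal H$.

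Thus $\mathcal F_0=\mathcal E$ has all the stated properties. ∎

## 6. Proofs of the consequences of Theorem 1.2

If $\mathcal F$ is connected, then $S=S_0$ and $C=T$. Hence $N/N_0\cong W/W_0$, and this group has odd order.

*Proof of Corollary 1.4.* Recollection 5.5 gives (1)⇒(3). If (3) holds, then $W=W_0$, so $N=N_0$. By (5.1), $\mathcal F=\mathcal F_0$, which gives (2) by the minimality of $\mathcal F_0$. If (2) holds, then $\mathcal F=\mathcal F_0\cong\mathcal F_X$. ∎

*Proof of Theorem 1.1.* Let $\mathcal F$ be simple, with $S$ infinite. Then $\mathcal F=\mathcal F_0\cong\mathcal F_X$. Put $Z=\bigcap_\sigma Z_\sigma$, the center of the root datum. It is fixed pointwise by $N_0$ and by all elementary automorphisms. So every morphism extends to one which is the identity on $Z$. An involution in $Z$ would therefore generate a proper normal subsystem, and so $Z=1$.

A center-free root datum is a product of irreducible ones [AG09, §8.3]. The corresponding factors of $X$ give normal subsystems, so $\mathbf D_{\mathcal F}$ is irreducible. By [AG09, Thm. 8.1], it belongs to $\mathrm{DI}(4)$ or to a simple Lie group with center of odd order. Dividing out this center does not change the 2-adic root datum.

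Conversely, let $\mathcal F=\mathcal F_X$ with $\mathbf D_X$ irreducible and center-free, and let $\mathcal H$ be normal over $R\ne1$. If $R$ is infinite, then $R^\circ$ is a non-trivial $W$-invariant subtorus. So $R\ge T$, and $\mathcal H=\mathcal F$ by Corollary 1.4.

If $R$ is finite, then the divisible group $T$ centralizes it, so $R\le C=T$. Some $Z_\sigma$ does not contain $R$, and by $W$-invariance we may assume $R_\sigma\subseteq S$. Then $R$ meets $Z_\sigma y_\sigma$. For $\xi\in R_\sigma$, the morphism $\iota_\xi^{-1}$ moves this coset out of $T$, contradicting strong closure. ∎

*Proof of Theorem 1.3.* *Uniqueness.* Let $\mathcal F$ be connected. By Proposition 7.2, $N$ induces on $N_0$ exactly those automorphisms of the normalizer extension whose restriction to $T$ lies in $W$. So (5.1) describes $\mathcal F$ in terms of $(\mathbf D,\Gamma)$. More precisely, by Propositions 7.2 and 5.3, every isomorphism of pairs is induced by an isomorphism of systems.

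*Existence.* Given $(\mathbf D,\Gamma)$, let $\mathcal E=\mathcal F_X$, with groups $S\le N_0$. Let $G$ be the group of automorphisms of the normalizer extension $N_0$ which preserve $S$ and map into $\Gamma$. By Proposition 7.2 and the Frattini argument, $G$ maps onto $\Gamma$, and the kernel acts through $\mathrm{Aut}_{\mathcal E}(S)$. By Step 1 above, $G$ preserves $\mathcal E$. So the maps $\gamma\varphi$, with $\gamma\in G$ and $\varphi$ in $\mathcal E$, form a fusion system $\mathcal F$.

The two systems have the same fully normalized subgroups and the same fully centralized subgroups. The Sylow axiom for $\mathcal F$ holds because $\mathrm{Aut}_{\mathcal F}(P)/\mathrm{Aut}_{\mathcal E}(P)$ is a subquotient of $\Gamma$. The extension axiom holds because each $\gamma$ is defined on all of $S$. The continuity axiom holds because $\Gamma$ is finite. Thus $\mathcal F$ is saturated and connected. Since $|\Gamma|$ is odd, $\mathcal F$ has the same reflections and coroots as $\mathcal E$, so its invariants are $(\mathbf D,\Gamma)$.

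*The classifying space.* The systems $\mathcal E$ and $\mathcal F$ have the same centric subgroups. We claim that if $\gamma\in\mathrm{Aut}_{\mathcal F}(S)$ restricts to an $\mathcal E$-morphism on a centric subgroup $P$, then $\gamma\in\mathrm{Aut}_{\mathcal E}(S)$. By continuity we may take $P$ maximal. The restriction extends in $\mathcal E$ over $N_S(P)$, and the extension differs from $\gamma$ by conjugation in $Z(P)$ [BLO14, Lem. 2.4]. So $N_S(P)=P$, and $P=S$ as claimed.

Hence $\gamma\varphi\mapsto[\gamma]$ defines a functor $\chi:\mathcal L\to\Gamma$. Its kernel $\mathcal L_0$ is a centric linking system for $\mathcal E$. At each object, every element of $\Gamma$ is the value of $\chi$ on some isomorphism. So $|\mathcal L_0|$ is equivalent to the covering of $|\mathcal L|$ defined by $\chi$.

The space $|\mathcal L_0|$ is 2-good [BLO07, §4], with completion $BX$ by [LL]. Fiberwise completion therefore gives a fibration
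$$BX\to Y\to B\Gamma\qquad\text{with}\qquad Y^\wedge_2\simeq B\mathcal F .$$
Restriction to $T$ shows that its monodromy is the inclusion of $\Gamma$ in $\mathrm{Out}(\mathbf D)\cong\mathrm{Out}(BX)$. By [AG09, Thm. 1.2], the higher homotopy groups of $B\mathrm{Aut}(BX)$ are $\mathbb Z_2$-modules. They have no higher $\Gamma$-cohomology, so the monodromy determines the fibration. Thus $Y\simeq BX_{h\Gamma}$.

*Automorphisms.* By [BLO07, §7], $\mathrm{Out}(B\mathcal F)$ is the group of isotypical self-equivalences of $\mathcal L$, up to natural isomorphism. Each class is represented by an automorphism of $\mathcal L$ lying over an automorphism of $\mathcal F$. Restriction to $T$ thus gives a homomorphism
$$\mathrm{Out}(B\mathcal F)\to N_{\mathrm{Out}(\mathbf D)}(\Gamma)/\Gamma .$$
It is onto by the uniqueness part and [LL].

An element of the kernel has a representative which is the identity on $T$. This representative preserves $\mathcal F_0$ and $\chi$, so it induces a self-equivalence of $Y$ over $B\Gamma$. On the fiber it is homotopic to the identity, by [AG09, Thm. 1.2]. The obstructions to a fiberwise homotopy to the identity lie in the groups $H^i(\Gamma;\pi_{i+1}B\mathrm{Aut}(BX))$ for $i\ge1$, and these vanish. ∎

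## 7. Appendix: Normalizer extensions of $\mathbb Z_2$-root data

Let $\mathbf D=(W_0,L,\{\mathbb Z_2b_\sigma\})$ be a root datum. Put $T=(L\otimes\mathbb Q)/L$, $T_\sigma=[T,\sigma]$ and $h_\sigma=b_\sigma/2$.

**Recollection 7.1.**

1. For each conjugacy class of reflections there is a character $W_0\to\{\pm1\}$ which is $-1$ on that class and $1$ on all other reflections [LT, Ch. 9]. Hence a generating set of reflections meets every class of reflections.
2. The stabilizer of a vector is generated by reflections (Steinberg; see [LT, Ch. 9]).
3. The group $W_0$ is a product of a Weyl group and copies of $W_{\mathrm{DI}(4)}$ [AG09, Thm. 8.1]. The latter has rank 3, and contains $W(B_3)$ as a reflection subgroup of index 7 [DW93]. So $W_0$ has a reflection subgroup $W'$ of odd index which is a Weyl group. The reflection groups of rank two have type $A_1\times A_1$, $A_2$, $B_2$ or $G_2$.

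A *normalizer extension* of $\mathbf D$ is an extension $1\to T\to M\to W_0\to1$ inducing the given action, together with a coset $R_\sigma$ of $T_\sigma$ over each reflection $\sigma$, such that:

- $M$ permutes the $R_\sigma$ by conjugation;
- the elements of $R_\sigma$ have square $h_\sigma$;
- $R_\sigma$ and $R_\tau$ commute elementwise whenever $\sigma\ne\tau$ commute and no third reflection fixes $L^\sigma\cap L^\tau$ pointwise.

Isomorphisms of normalizer extensions are required to preserve the family of cosets.

**Proposition 7.2.** *An isomorphism of root data extends to an isomorphism between any normalizer extensions of them. The extension is unique up to conjugation by $T$.*

*Proof.* We may assume that $M$ and $M'$ are normalizer extensions of the same datum, and that the given isomorphism is the identity. We will use that
$$T\to\prod_\sigma T_\sigma,\quad t\mapsto(t\sigma(t)^{-1}),\quad\text{is onto}\tag{7.1}$$
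whenever $\sigma$ runs over a set of reflections with linearly independent roots.

*Braid relations.* Call a subgroup *parabolic of rank two* if it is generated by all reflections fixing the intersection of two distinct reflecting hyperplanes. Let $\sigma,\tau$ be simple reflections of such a subgroup, with $\sigma\tau$ of order $m$. For $\xi\in R_\sigma$ and $\eta\in R_\tau$, we claim that
$$d=(\xi\eta\xi\cdots)(\eta\xi\eta\cdots)^{-1}=1,$$
where both products have $m$ factors. For $m=2$ this holds by assumption.

In general, $d$ is the product of $\xi$ with a conjugate of $\xi^{-1}$ or $\eta^{-1}$, and this conjugate lies over $\sigma$. So $d\in R_\sigma R_\sigma=T_\sigma$. By symmetry $d\in T_\tau$.

Write $\sigma(l)=l-\lambda_\sigma(l)v_\sigma$ with $v_\sigma$ primitive in $L$, and similarly for $\tau$. If $T_\sigma\cap T_\tau\ne1$, then $v_\sigma\equiv v_\tau$ modulo $2L$. So $\lambda_\sigma(v_\tau)$ and $\lambda_\tau(v_\sigma)$ are both even. But their product is $1$, $2$ or $3$ for $m=3,4,6$. Hence $d=1$.

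*Existence.* Form the difference of the two extensions,
$$E=(M\times_{W_0}M')/\{(t,t):t\in T\}.$$
The image $E_\sigma$ of $R_\sigma\times R_\sigma'$ is a coset of $T_\sigma$ consisting of involutions. We need a homomorphic section $W_0\to E$ sending each $\sigma$ into $E_\sigma$, since its preimage is then the graph of the desired isomorphism.

By the braid relations, such a section exists over each parabolic subgroup of rank two. Hence, for any distinct reflections $\sigma,\tau$, some pair in $E_\sigma\times E_\tau$ has product of the same order as $\sigma\tau$. By (7.1) all pairs in $E_\sigma\times E_\tau$ are $T$-conjugate, so all have this property. The Coxeter presentation now gives a section of the required kind over $W'$.

Since $W'$ has odd index, $E$ splits, say $E=T\rtimes W_0$. The coset $E_\sigma$ defines a class
$$k_\sigma\in H^1(\langle\sigma\rangle;T)=\ker(1+\sigma)/T_\sigma ,$$
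and conjugation permutes these classes. The section over $W'$ defines $\kappa\in H^1(W';T)$, which restricts to $k_\sigma$ for every reflection $\sigma\in W'$.

Let $\sigma$ be any reflection of $W_0$. By the double coset formula, the transfer of $\kappa$ restricts on $\langle\sigma\rangle$ to $f k_\sigma$, where $f$ is the number of fixed points of $\sigma$ on $W_0/W'$. As $f$ is odd and $2k_\sigma=0$, this restriction is $k_\sigma$. A cocycle representing the transfer gives the required section.

*Uniqueness.* An automorphism of $M$ which is the identity on $T$ and preserves the cosets $R_\sigma$ is given by a cocycle $c:W_0\to T$ with $c(\sigma)\in T_\sigma$. By (7.1), we may change $c$ by a coboundary so that it vanishes on the simple reflections of $W'$. Restriction from $H^1(W_0;T)$ to $H^1(W';T)$ is injective, so $c$ is a coboundary. ∎
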